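# A rank-three Frey motive: the asymptotic Fermat conjecture for odd coefficients, and the equation $x^2+y^{2n}=z^3$

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

**Theorem A.** Let $A,B,C$ be odd integers. For every sufficiently large integer $n$, the equation
$$Ax^n+By^n+Cz^n=0$$
has no solution in non-zero integers.

**Theorem B.** Let $n\ge 3$. The only solutions of
$$x^2+y^{2n}=z^3$$
in non-zero coprime integers have $n=4$ and $(x,y,z)=(\pm1549034,\pm33,15613)$.

**Previous results.** Theorem A is the asymptotic Fermat conjecture for all odd coefficients. It was known when the $S$-unit equation attached to $2ABC$ has no obstructing solution (Serre and Mazur [Ser], Kraus [Kra]). For example, it was known when all primes dividing $ABC$ are $1 \bmod 12$ (Dieulefait–Soto [DS]); see [Sah] for recent criteria of this kind. For arbitrary odd pairwise coprime coefficients, Halberstadt and Kraus [HK] treated a positive density of prime exponents. Already $x^p+y^p=31z^p$ is obstructed, by $1+31=32$. We do not treat even coefficients, and we do not estimate the bound on $n$.

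Theorem B was known for $n\le10^7$ and for $n\equiv-1\pmod 6$ (Bruin [Bru], Chen [Che], Dahmen [Dah]; see [BCDY]). The obstruction is $46^2+3^4=13^3$. Michaud-Jacobs [MJ] solved the subfamily $x^2+y^{2n}=z^{3m}$ for $m=7$, and for prime $m$ and prime $n>C(m)$, with $C(11)=10^{2930}$. Theorem B, together with [BEN] for $n=2$, shows that this subfamily has no non-zero coprime solutions for any $m,n\ge2$.

**Method.** The Frey curve of $a+b=c$ has minimal discriminant $2^{-8}(abc)^2$, so the prime 2 survives level lowering. We use instead the rank-three motive of
$${}_3F_2(\tfrac13,\tfrac13,\tfrac13;1,1;a/c).$$
After a twist its monodromy is unipotent at all three cusps, and its only wild prime is 3. Level lowering on $U(3)$ therefore removes the prime 2. Since $abc$ is always even, this gives a contradiction.

Hypergeometric Frey objects of rank two go back to Darmon [Dar]. In rank three the main difficulty is automorphy, since potential automorphy would not suffice. We prove it by a 2–3 switch, in the spirit of Wiles's 3–5 switch and of [BCGP]. The new arguments use no machine computation.

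## 2. Quoted results

Let $F$ be a CM field with maximal totally real subfield $F^+$. Write $\epsilon$ for the cyclotomic character and $\omega$ for a primitive cube root of unity. Frobenius elements are geometric. We call $\rho:G_F\to GL_3(\overline{\mathbb Q}_\ell)$:

- *polarized* if it is almost everywhere unramified and $\rho^c\cong\rho^\vee\epsilon^{-2}$;
- *automorphic* if $\rho^{ss}\cong r(\pi)$ for a conjugate self-dual cuspidal representation $\pi$ of $GL_3(\mathbb A_F)$ of weight zero;
- *special at $v$* if, on an open subgroup of $G_{F_v}$, it is upper triangular with diagonal $(1,\epsilon^{-1},\epsilon^{-2})$.

Below, $\pi$ and $\pi'$ always denote representations of this kind.

**(A1)** Each $\pi$ is tempered, and local–global compatibility holds at every finite place [Car]. Hence $r(\pi)$ is special at $v$ exactly when $\pi_v$ is a twist of the Steinberg representation.

**(A2)** Automorphy ascends and descends along solvable Galois CM extensions over which $\rho$ stays irreducible [BLGGT, Lemma 2.2.2]. There are solvable totally real Galois extensions with finitely many prescribed completions, linearly disjoint from a given finite extension [CHT, Lemma 4.1.2].

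**(A3)** Let $G$ be a totally definite unitary group attached to a central simple $F$-algebra of degree 3. Base change matches the automorphic packets of $G$ that are trivial at infinity and have cuspidal transfer with those $\pi$ that are square-integrable where the algebra ramifies. It is compatible with local base change, and every member of such a packet is automorphic [Rog, Chs. 13–14]; see also [CHT, §3.3].

**(A4) Level lowering.** Let $p>7$ be unramified in $F$. Let $\rho$ be an automorphic $p$-adic representation, crystalline above $p$, with $\bar\rho|_{G_{F(\zeta_p)}}$ absolutely irreducible. Let $\Sigma$ be a finite set of places of $F^+$, prime to $p$ and containing those ramified in $F$, such that $\bar\rho$ is unramified outside $\Sigma$ and $p$. Then $\bar\rho\cong\bar r(\pi')$, where $\pi'$ is unramified outside $\Sigma$ and $r(\pi')|_{I_v}\cong\rho|_{I_v}$ for $v$ above $\Sigma$.

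Indeed, $\rho$ is Fontaine–Laffaille, hence potentially diagonalizable. By Bellovin–Gee [BG, §5], $\bar\rho$ has a polarized lift that is unramified outside $\Sigma$ and $p$ and lies on the same local components as $\rho$ at these places. The places need not split in $F$. This lift is automorphic by [BLGGT, Theorem 4.2.1]. The local assertions follow from (A1) and [BLGGT, Lemmas 1.3.2, 1.3.4].

## 3. Hypergeometric sheaves

Let $\alpha_1,\alpha_2,\alpha_3\in\mathbb Q/\mathbb Z$ be non-zero, with orders $N_i$, and put $N=\operatorname{lcm}(N_i)$. For $t\in X=\mathbb P^1\setminus\{0,1,\infty\}$ define a surface and a cover of it by
$$T_t:\ x_1x_2x_3=t,\ x_i\ne1,\qquad\qquad Y_t:\ y_i^{N_i}=1-x_i .$$
The $\alpha_i$ give a character $\chi$ of the covering group $\prod\mu_{N_i}$, faithful on each factor. For a prime $\lambda\mid\ell$ of $\mathbb Q(\zeta_N)$, let $\mathcal H(\alpha)_t$ be the $\chi$-part of the $\lambda$-adic cohomology $H^2_c(Y_t)$.

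The closure of $T_t$ in $(\mathbb P^1)^3$ is smooth, with relative normal crossings boundary, wherever $t(1-t)$ is invertible. So $\mathcal H(\alpha)$ is lisse on $X$ over $\mathbb Z[\zeta_N,1/N\ell]$. It has the following properties.

**(H1)** It is Katz's hypergeometric sheaf, with trace function $\sum_{x_1x_2x_3=t}\prod\chi_i(1-x_i)$. It is geometrically irreducible of rank 3 and pure of weight 2. Its Frobenius polynomials have coefficients in $\mathbb Z[\zeta_N]$ and are independent of $\lambda$. The local monodromy $g_0$ is regular unipotent and $g_1$ is a pseudo-reflection. The eigenvalues of $g_\infty^{\pm1}$ are the $e^{2\pi i\alpha_j}$ [Kat, §§8.2–8.4].

**(H2)** In a suitable basis, $g_0^{-1}$ and $g_\infty$ are companion matrices. If their characteristic polynomials are coprime modulo $\lambda$, the reduction is absolutely irreducible [BH, §3]. In that case, (H1) shows that the reduction is unchanged when elements of $\ell$-power order are added to the $\alpha_i$.

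**(H3)** By purity and the trace function, $\mathcal H(-\alpha)\cong\mathcal H(\alpha)^\vee(-2)$. Hence $\mathcal H(\alpha)_t$ is polarized when $\zeta_N\in F$ and $t\in F^+$.

**(H4)** The Hodge–Tate weights are $0,1,2$ at every embedding, because regular unipotent monodromy forces the types $(0,0),(1,1),(2,2)$ in the limit mixed Hodge structure. So $\epsilon^3\det\mathcal H(\alpha)_t$ has finite order. If $v\mid\ell$ and $Nt(1-t)$ is a unit at $v$, then $\mathcal H(\alpha)_t$ is crystalline at $v$. Indeed, toric resolution gives a compactification of $Y_t$ with good reduction, and $\mathcal H(\alpha)_t$ injects into its $H^2$ by purity.

Let $v\mid q$ be a place of a number field $F\ni\zeta_N$. Put $r_i=1$ if $q\nmid N_i$, and $r_i=|N_i|\,|q|^{1/(q-1)}$ otherwise.

**Lemma 3.1.** If $t\in F$ and $0<|t|_v<r_1r_2r_3$, then for every $\lambda$ the representation $\mathcal H(\alpha)_t$ has a non-zero $G_{F_v}$-fixed vector and is special at $v$.

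*Proof.* Work with Berkovich spaces over $\mathbb C_q$. Let $\Delta$ be the triangle $\{|x_i|\le r_i\}$ in the skeleton of the torus $x_1x_2x_3=t$. Let $Z$ be its preimage in the topological space $|Y_t^{an}|$.

Over the interior $\Delta^\circ$ the binomial series $(1-x_i)^{1/N_i}$ converge. So the cover splits there, into sheets fixed by $G_{F_v}$. On the open edge $|x_i|=r_i$, the $i$-th cover induces a non-trivial Kummer or Artin–Schreier extension of residue fields, while the other two split. The stabilizers over this edge, and by continuity over its endpoints, therefore contain an element on which $\chi\neq1$. Thus $H^2(Z)_\chi=H^2_c(\Delta^\circ)$ is a line with trivial Galois action.

Since $|Y_t^{an}|$ has dimension at most 2, the restriction $H_c^2(|Y_t^{an}|)\to H^2(Z)$ is surjective. By [Ber, Theorem 1.1], $H^2_c(|Y_t^{an}|,\mathbb Q_\ell)$ embeds equivariantly in étale cohomology for every $\ell$, including $\ell=q$, and Galois acts on it through a finite quotient. This gives the fixed vector.

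Applying this to $-\alpha$ gives a quotient $\epsilon^{-2}$, by (H3). The middle character is determined up to finite order by (H4). ∎

We use three sheaves:
$$\mathcal V=\mathcal H(\tfrac13,\tfrac13,\tfrac13),\qquad\mathcal U=\mathcal H(\tfrac14,\tfrac12,\tfrac34),\qquad \mathcal W=\mathcal H(\tfrac7{12},\tfrac56,\tfrac1{12}).$$
By (H2), $\mathcal W\equiv\mathcal V$ at primes $\lambda\mid2$, and $\mathcal W\equiv\mathcal U$ at primes $\lambda\mid 3$.

## 4. A lifting theorem at 2 and 3

The ordinary lifting theorems of [Th1] and [BCGP, §5] do not apply directly. Our fields contain $\omega$, and our mod 2 image can have a quotient of order 2. We prove what we need by Taylor's method [Tay], counting dual Selmer groups as in Thorne [Th2].

**Theorem 4.1.** Let $F\ni\zeta_{12}$ be a CM field. Let $\rho,\rho'$ be polarized $\ell$-adic representations, special at all $v\mid\ell$, with the same absolutely irreducible reduction $\bar\rho$. Put $H=\bar\rho(G_F)$, and assume one of the following:

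(a) $\ell=3$ and $H$ has projective image $S_4$;

(b) $\ell=2$ and $H$ has an absolutely irreducible normal subgroup $P$ of order 27 and 2-power index.

If $\rho'$ is automorphic, then so is $\rho$.

*Proof.* Take a sufficiently large coefficient ring $\mathcal O$, with uniformizer $\varpi$ and residue field $k$. Note that $F=F^+(i)=F^+(\omega)$ is unramified over $F^+$ at all finite places. Let $L/F$ be the extension cut out by $\bar\rho$, and put $\Gamma=\operatorname{Gal}(L/F^+)$.

**Step 1: base change.** In case (b), first replace $F^+$ by the maximal totally real subfield of the 2-extension $L^P$. Then $\Gamma/P$ is generated by complex conjugations.

Let $\ell^e$ bound the order of $\ell$-power roots of unity in extensions of $F$ of degree at most 3. Make a solvable base change disjoint from $L(\zeta_{\ell^\infty})$; this preserves $\Gamma$ and $e$. Let $T$ consist of the places of $F^+$ above $\ell$, together with a finite set $T_0$ containing all other places where $\rho$ or $\rho'$ ramifies. We can arrange that:

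- every place of $T$ splits in $F$, and $\bar\rho$ is trivial there;
- above $\ell$, both $\rho$ and $\rho'$ are triangular with diagonal exactly $(1,\epsilon^{-1},\epsilon^{-2})$;
- at $v\in T_0$, inertia acts unipotently in both, and $\mathrm Nv\equiv1\pmod{\ell^{e+2}}$.

Put $d=[F^+:\mathbb Q]$. Identify each split place with a chosen place of $F$ above it.

**Step 2: local rings.** Let $v\mid\ell$ and $m=[F_v:\mathbb Q_\ell]+2$. The maximal pro-$\ell$ quotient of $G_{F_v}$ is a Demushkin group, with $m$ generators and one relation.

An upper triangular lift with diagonal $(1,\epsilon^{-1},\epsilon^{-2})$ is given by $3m$ matrix entries. The relation imposes nothing in positions $(1,2)$ and $(2,3)$, because $H^2(F_v,\mathcal O(1))\cong\mathcal O$. In position $(1,3)$ it imposes one equation. Modulo $\varpi$ this equation is the cup product, a non-degenerate quadratic form in $2m$ variables. These lifts are therefore represented by an $\mathcal O$-flat domain $B_v$ of dimension $3m$.

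Now consider pairs consisting of a lift and a stable flag with graded pieces $\mu,\mu\epsilon^{-1},\mu\epsilon^{-2}$, where $\mu$ is unramified. They form a projective scheme over the universal lifting ring. Its closed fibre is the flag variety, which is connected. Its completed local rings at closed points are power series rings in four variables over $B_v$, up to extension of $\mathcal O$. So this scheme is integral. Its image defines a geometrically integral quotient $R_v$ of the lifting ring, of dimension at most $10+3[F_v:\mathbb Q_\ell]$.

For $v\in T_0$, let $\xi$ be a triple of characters of $k(v)^\times$ of order dividing $\ell^2$. Let $R_v^\xi$ classify lifts on which inertia has the characteristic polynomial given by $\xi$. We use the trivial triple $1$ and a triple $\xi$ of distinct characters. The following facts are [Tay, Proposition 3.1]; see [Th1, §3] and [BCGP, §5] for small $\ell$.

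- Both rings are equidimensional of dimension 10, with generic points of characteristic zero, and they agree modulo $\varpi$.
- $\operatorname{Spec}R_v^\xi$ is geometrically irreducible.
- Each generic point of $\operatorname{Spec}R_v^1/\varpi$ lies on a unique component of $\operatorname{Spec}R^1_v$.

The completed tensor products $R^1_{loc}$ and $R^\xi_{loc}$ over $T$ have dimension at most $1+9|T|+3d$.

**Step 3: Taylor–Wiles primes.** Consider sets $Q$ of places that split completely in $F(\zeta_{\ell^{n+e}})$ and at which $\bar\rho(\mathrm{Frob}_v)$ is semisimple with a chosen simple eigenvalue. At $v\in Q$ we allow ramification only on the corresponding rank-one summand.

We deform $\bar\rho$ as a polarized representation of $G_F$. Framing at $T$ adds $9|T|-1$ variables. A deformation carries a pairing, unique up to a scalar, and symmetric because the rank is odd. So it extends, with one free parameter, to a homomorphism from $G_{F^+}$ to the group $\mathcal G_3$ of [CHT, §2.1]. The framed ring is therefore generated over the local ring of Step 2 by
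$$g=\dim \mathrm{Sel}_Q+\sum_{v\in T}h^0(F^+_v,\mathrm{ad})-h^0(F^+,\mathrm{ad})-1$$
elements. Here $\mathrm{Sel}_Q\subset H^1(F^+,\mathrm{ad})$ consists of the classes that are trivial at $T$, of the allowed type at $Q$, unrestricted at infinity, and unramified elsewhere.

Apply the Greenberg–Wiles formula. Each $v\in Q$ contributes 1. Complex conjugation acts on $\mathrm{ad}$ as minus a transpose, so each real place contributes $h^1-h^0=-3$; this is $0-3$ for $\ell=3$ and $3-6$ for $\ell=2$. The scalars give $h^0(F^+,\mathrm{ad}(1))=1$. Hence
$$g=\dim \mathrm{Sel}_Q^\perp+|Q|-3d-2.\tag{1}$$
Classes in $\mathrm{Sel}_Q^\perp$ are trivial at all real places.

We claim that for every $n$ there is a set $Q$, of size independent of $n$, with $\dim\mathrm{Sel}^\perp_Q\le1$.

Write $F(\zeta_{\ell^{n+e}})=FF_n$, where $F_n/F^+$ is totally real with cyclic Galois group $C_n$ of $\ell$-power order. Then $F_n\cap L=F^+$. In case (a) this holds because $H$ has no quotient of order 3, and in case (b) it holds by Step 1. So $\operatorname{Gal}(LF_n/F^+)=\Gamma\times C_n$. The dual Selmer classes inflated from this group lie in $\operatorname{Hom}(C_n,k)$, which has dimension at most one:

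- In case (a), $\bar\rho$ is a twist of the rotation representation of the cube, which is projective in characteristic 3. So $H^1(H,\mathrm{ad})=0$ and $\mathrm{ad}^H=k$.
- In case (b), $\mathrm{ad}=\mathrm{ad}^0\oplus k$. The first summand has no cohomology, since $P$ has odd order and $(\mathrm{ad}^0)^P=0$. A homomorphism to $k$ that vanishes on all complex conjugations vanishes on $\Gamma$, by Step 1.

Next, the projectors onto simple eigenlines of semisimple elements of $H$ span $M_3(k)$. In case (a), the involutions give the symmetric matrices and the rotations of order 4 give the antisymmetric ones. In case (b), $P$ spans $M_3(k)$ and its non-central elements have distinct eigenvalues.

Let $\varphi$ be a dual Selmer cocycle whose class is not inflated. Choose $\gamma\in G_{LF_n}$ with $\varphi(\gamma)\ne0$. Choose such a projector $\mathbf e$, belonging to $h\in H$, with $\operatorname{tr}(\mathbf e\varphi(\gamma))\neq0$. Lift $h$ to $\sigma\in G_{FF_n}$. Then $\operatorname{tr}(\mathbf e\varphi)$ is non-zero at $\sigma$ or at $\gamma\sigma$. Chebotarev's theorem gives a prime that lowers $\dim\mathrm{Sel}^\perp$ by one. Iterating proves the claim. By (1), we may take $g=|Q|-3d-1$.

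**Step 4: automorphic forms.** Let $G$ be the definite unitary group of a degree 3 division algebra over $F$ ramified exactly above $\ell$. There is no parity obstruction in odd degree.

Consider $\mathcal O$-valued forms on $G$, localized at $\bar\rho$. Take maximal compact level above $\ell$, Iwahori level with character $1$ or $\xi$ at $T_0$, and hyperspecial level elsewhere. Call the resulting modules $M^1$ and $M^\xi$. By (A1) and (A3), their Galois representations satisfy the conditions of Step 2, and $M^1\ne0$ because $\rho'$ is automorphic.

For $v\in Q$, let $\Delta_v$ be the quotient of $k(v)^\times$ of order $\ell^n$. The usual level structures and Hecke projectors [Th1, §5] give modules $M_Q^1$ and $M_Q^\xi$. They satisfy the local condition at $Q$, and their $\prod\Delta_v$-invariants are $M^1$ and $M^\xi$.

An element of $G(F^+)$ of $\ell$-power order has order dividing $\ell^e$. Hence the finite isotropy groups map trivially to each $\Delta_v$ and are killed by $\xi$. (This device is from [KW].) It follows that $M_Q^1$ and $M_Q^\xi$ are free over $\mathcal O[\prod\Delta_v]$ and agree modulo $\varpi$.

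**Step 5: patching.** Patch simultaneously, as in [Tay, §4]. For $*\in\{1,\xi\}$ we obtain a non-zero finite module $M^*_\infty$ over $R^*_\infty=R^*_{loc}[[x_1,\dots,x_g]]$. The two modules agree modulo $\varpi$, and
$$\operatorname{depth}M^*_\infty\ge1+|Q|+(9|T|-1)\ge\dim R_\infty^*.$$
So both supports are unions of irreducible components.

Since $\operatorname{Spec}R^\xi_\infty$ is irreducible, $M^\xi_\infty$ has full support. Hence $M_\infty^1/\varpi$ has full support over $R^1_\infty/\varpi$. By the uniqueness property in Step 2, $M^1_\infty$ has full support. Therefore $\rho$ lies in the support of $M^1$, and (A2) finishes the proof. ∎

## 5. Automorphy of $\mathcal V_t$

For $t\ne0,1$, put $D=-t(1-t)^2$ and
$$E_t:\ y^2=x^3+Dx,\qquad P_t=\bigl(1-t,(1-t)^2\bigr),\qquad \tau(x,y)=-D/x^2 .$$
The map $\tau$ is the quotient by $\mu_4$. It has ramification indices $4,2,4$ over $0,1,\infty$, and it satisfies $\tau(O)=0$ and $\tau(P_t)=t$. The triplication formula gives $\tau\circ[3]=\phi\circ\tau$, where
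$$\phi(s)=s\left(\frac{s^2+6s-3}{3s^2-6s-1}\right)^4.$$

**Theorem 5.1.** Let $K$ be totally real and $t\in K\setminus\{0,1\}$. Suppose that:

1. $v(t)>0$ for all $v\mid2$;
2. $E_t[3]$ is an irreducible $\mathbb F_3[G_K]$-module;
3. $P_t\notin3E_t(K)$.

Then $\mathcal V_t$ is automorphic over $K(\omega)$.

The 3-division polynomial of $E_t$ is $3x^4+6Dx^2-D^2$. So condition 2 holds unless $\sqrt3\in K$ and one of $t(3\pm2\sqrt3)$ is a square in $K$.

*Proof.* **Step 1: $\mathcal V$ modulo 2.** The geometric monodromy group is an absolutely irreducible subgroup of $GL_3(\mathbb F_4)$, and it contains the scalars $\langle g_\infty^4\rangle$. The generators $g_0,g_1,g_\infty$ have projective orders $4,2,4$. So the projective group $J$ is a quotient of the triangle group $\mathbb Z[i]\rtimes\mu_4$.

Let $\Lambda\subset J$ be the image of $\mathbb Z[i]$, and let $P\subset GL_3(\mathbb F_4)$ be its preimage. By Clifford theory, $P$ is absolutely irreducible. As $\Lambda$ is abelian, this forces $|\Lambda|=9$. Thus $|P|=27$ and $J=(\mathbb Z[i]/3)\rtimes\mu_4$. The corresponding geometric cover of $X$ is $\tau\circ[3]$.

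The centralizer of $J$ in $PGL_3(\mathbb F_4)$ is trivial, because $J$ has no character of order 3. So the arithmetic projective monodromy lies in $\operatorname{Aut}(J)$, in which $\Lambda$ is normal of index 16. Its action on the nine Sylow 2-subgroups of $J$ defines a cover that is geometrically isomorphic to $\phi$. Since $\phi$ has no non-trivial automorphisms, the isomorphism is defined over $\mathbb Q(\omega)$.

Now $\phi^{-1}(t)\cong\{R:3R=P_t\}$. The group $G_K$ acts on this set by affine maps, whose linear parts form a 2-group by complex multiplication. By condition 3 there is no fixed point, so the image contains a non-trivial translation. By condition 2 it contains all nine translations. Hence the image of $\bar{\mathcal V}_t$ contains $P$ as a normal subgroup of 2-power index. This remains true after adjoining $\sqrt3$ to $K$, which we now do.

**Step 2: $\mathcal U$ modulo 3.** Here the projective orders are $3,2,4$, so the geometric projective monodromy is $S_4$. This group is its own normalizer in $PGL_3(\overline{\mathbb F}_3)$, so it is also the arithmetic projective monodromy.

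The only non-trivial common quotient of $S_4$ and $J$ has order 2. The two double covers of $X$ differ, since only the one from $J$ ramifies at 0. So the $S_4$-cover and the $J$-cover are geometrically disjoint.

**Step 3: the switch.** Embed $E_t$ as a plane cubic using the divisor $2(O)+(-P_t)$. Its flexes are the points $R$ with $P_t+3R=O$.

Make a solvable totally real base change, preserving the image of $\bar{\mathcal V}_t$, so that all flexes are rational over every completion above 2 and 3. At each of these places, and at each real place, there is then a line through three distinct rational flexes.

By Hilbert irreducibility with weak approximation, choose a sufficiently general $K$-rational line close to all these lines. It meets the cubic in points $R_1,R_2,R_3$. Put
$$K'=K(R_1,R_2,R_3),\qquad F'=K'(\omega),\qquad t'=\tau(P_t+3R_1).$$
We can arrange that:

- $K'/K$ is a totally real $S_3$-extension that preserves the image of $\bar{\mathcal V}_t$;
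- $t'$ is as small as we wish at all places above $2$, $3$ and $\infty$;
- $\mathcal U_{t'}$ modulo 3 has projective image $S_4$ on $G_{F'}$, by Step 2.

The pullback of the projectivization of $\bar{\mathcal V}$ along $R\mapsto\tau(P_t+3R)$ is geometrically constant. Comparing its fibres at $O$ and $R_1$ gives $\bar{\mathcal V}_{t'}\cong\bar{\mathcal V}_t\otimes\theta$ on $G_{F'}$, with $\theta^3=1$. By polarization, $\theta\theta^c$ is a self-twist of $\bar{\mathcal V}_t$. Replacing $\theta$ by $\theta\cdot\theta\theta^c$, we may assume that $\theta^c=\theta^{-1}$.

**Step 4: lifting.** Write $t'=4s(1-s)$. Then $K'(s)$ is totally real, because $t'$ is small at the real places. Clausen's identity reads
$${}_3F_2(\tfrac14,\tfrac12,\tfrac34;1,1;4s(1-s))={}_2F_1(\tfrac14,\tfrac34;1;s)^2 .$$
It identifies the pullback of $\mathcal U$ geometrically with $\operatorname{Sym}^2H^1(C_s)$, where $C_s:y^2=x(x^2+2x+s)$. By Schur's lemma and (H4), the two differ arithmetically by a character of finite order.

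The projective image of $C_s[3]$ over $F'(s)$ contains $A_4$. So $C_s$ is modular over $K'(s)$ by [FLS, Theorem 3]. By the Gelbart–Jacquet lift and (A2), $\mathcal U_{t'}$ is automorphic over $F'$.

By Lemma 3.1, $\mathcal U_{t'}$ and $\mathcal W_{t'}$ are special above 2 and 3, and $\mathcal V_t$ is special above 2. Theorem 4.1(a) shows that $\mathcal W_{t'}$ is automorphic. Lift $\theta$ to a cubic character. Then $\mathcal W_{t'}\otimes\theta^{-1}\equiv\mathcal V_t$ at $\lambda\mid2$, so Theorem 4.1(b) shows that $\mathcal V_t$ is automorphic over $F'$. Descend by (A2). ∎

## 6. The Frey representation

Let $K$ be $\mathbb Q$ or $\mathbb Q(\sqrt3)$. Then $F=K(\omega)$ has class number one. Let $a+b=c$ with $a,b,c\in\mathcal O_K$ non-zero and pairwise coprime. Write $\kappa_c$ for the cubic Kummer character of $c$, normalized as in (H1), and define
$$V=\mathcal V_{a/c}\otimes\kappa_c\cong\mathcal V_{c/a}\otimes\kappa_a .$$
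The isomorphism comes from substituting $x_i\mapsto1/x_i$ in the trace function. The representation $V$ is polarized. We take its $\lambda$-adic realization, where $\lambda\mid p$ and $p>7$.

At $v\nmid3p$, Abhyankar's lemma shows that inertia acts through $g^{v(abc)}$, with $g$ unipotent. If $v\mid ac$, then $g$ is regular unipotent, and it remains so modulo $\lambda$ by (H2). Therefore
$$\bar V\text{ is unramified at }v\nmid 3p\text{ whenever }p\mid v(abc).\tag{2}$$
This includes the places above 2.

**Lemma 6.1.** Suppose that $abc$ is prime to $p$, and that we are given:

- a rational prime $r\ne3,p$ with $p\nmid v(ac)$ for every $v\mid r$;
- a multiple $M$ of 3 such that the eigenvalues of inertia above 3 on $V$ lie in $\mu_M$;
- a prime $\mathfrak q\nmid3pabc$ of $F$, with Frobenius polynomial $\Phi_{\mathfrak q}$ on $V$.

If $\bar V|_{G_{F(\zeta_p)}}$ is not absolutely irreducible, then one of the following holds:

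(i) $p\mid r^{Mm}-1$ for some $1\le m\le2[F:\mathbb Q]$;

(ii) $p$ divides the norm of $\Phi_{\mathfrak q}(\zeta)$ for some $\zeta\in\mu_M$. This norm is non-zero by purity.

*Proof.* Inertia at $v\mid r$ lies in $G_{F(\zeta_p)}$, and it preserves exactly one line and one plane of $\bar V$. So a subspace stable under $G_{F(\zeta_p)}$ is stable under $G_F$. Replacing $V$ by $V^\vee\epsilon^{-2}$, which only replaces $\alpha$ by $-\alpha$, we may assume that it is a line. Let $\psi$ be its character.

The character $\psi^M$ is unramified outside $p$. By Lemma 3.1, it is trivial on the decomposition groups above $r$. By Fontaine–Laffaille theory, $\psi$ is given on the units above $p$ by $\prod_\sigma\sigma^{\pm m_\sigma}$, with a common sign. Here $\sigma$ runs over the $[F:\mathbb Q]$ residual embeddings, and $m_\sigma\in\{0,1,2\}$.

Global reciprocity applied to the element $r$ gives $r^{Mm}\equiv1\pmod p$, where $m=\sum m_\sigma$. If $m>0$, this is (i). If $m=0$, then $\psi^M$ is everywhere unramified, hence trivial, and (ii) follows. ∎

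## 7. Proof of Theorem A

Let $S$ be a finite set of odd primes containing 3. A *$p$-triple* is a triple of non-zero coprime integers with $a+b=c$ and $p\mid v_q(abc)$ for all primes $q\notin S$.

**Theorem 7.1.** There is no $p$-triple for any prime $p>p_0(S)$.

*Proof.* Take a $p$-triple with $|abc|$ minimal. Throughout, "large" depends only on $S$.

**Step 1: the classical Frey curve.** Since $2^p\mid abc$, the suitably normalized Frey curve is semistable. By the theorems of Mazur, Wiles and Ribet, its mod $p$ representation arises from a weight 2 newform $f$ of level dividing $2\prod q$. The product is over the $q\in S$ with $p\nmid v_q(abc)$. There are no newforms of level dividing 6. So some prime $r\ge5$ in $S$ has $p\nmid v_r(abc)$.

Fix an odd prime $q_0\notin S$. If $q_0\mid abc$, then $a_{q_0}(f)\equiv\pm(q_0+1)$ modulo a prime above $p$, which bounds $p$. So $q_0\nmid abc$ for large $p$.

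For odd $q\notin S\cup\{p\}$, the eigenvalue $a_q(f)$ is congruent to an even integer of absolute value at most $q+1$. There are finitely many possible $f$. So for large $p$, as in [Kra], $a_q(f)\in2\mathbb Z$ for all odd $q\notin S$. If $p\mid abc$, then $a_p(f)\equiv\pm1\pmod p$ by [KO, Proposition 3]. This contradicts evenness and the Hasse bound. So $p\nmid abc$.

Permute the triple and change signs so that $2\mid a$ and $r\mid ac$. Put $t=a/c$.

**Step 2: automorphy.** Conditions 1 and 2 of Theorem 5.1 hold. Suppose that condition 3 fails. Then $t=\phi(m/n)$ for some coprime integers $m,n$. Put
$$f_1=m^2+6mn-3n^2,\qquad f_2=3m^2-6mn-n^2,$$
$$f_3=m^4-28m^3n+6m^2n^2-28mn^3+n^4 .$$
Then
$$t=\frac{mf_1^4}{nf_2^4},\qquad mf_1^4+(n-m)f_3^2=nf_2^4,\qquad f_1+f_2=4(m^2-n^2).$$

If $m$ and $n$ are both odd, then $v_2(f_1)=v_2(f_2)\in\{2,3\}$, contradicting $v_2(t)>0$. So they have opposite parity. Modulo $m$, $n$ and $n-m$ respectively, $(f_1,f_2,f_3)$ is congruent to
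$$(-3n^2,-n^2,n^4),\qquad(m^2,3m^2,m^4),\qquad(4n^2,-4n^2,-48n^4).$$
Also $f_1\equiv-8n^2\pmod{m+n}$. Hence $mf_1^4$ and $nf_2^4$ are coprime, and
$$abc=\pm\, mn(n-m)\cdot f_1^4f_2^4f_3^2,$$
where the two displayed factors share no prime other than 3.

So $(m,n-m,n)$ is a $p$-triple. It is smaller, because $|f_1+f_2|\ge4$ forces $|f_1f_2|>1$. This contradicts minimality. Hence $V$ is automorphic.

**Step 3: level lowering.** By (A1), ramification above 3 can be read from the 2-adic realization of $V$, which has coefficients in $\mathbb Q_2(\omega)$. The eigenvalues of inertia are roots of unity of degree at most 3 over that field, so they lie in a fixed $\mu_M$. The Swan conductor equals that of the reduction to $GL_3(\mathbb F_4)$. It is bounded, because $\mathbb Q_3(\omega)$ has only finitely many extensions of bounded degree.

Apply Lemma 6.1 with $\mathfrak q\mid q_0$. There are only finitely many possible $r$ and $\Phi_{\mathfrak q}$. So $\bar V|_{G_{F(\zeta_p)}}$ is absolutely irreducible for large $p$.

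By (H4), (2) and (A4), we have $\bar V\cong\bar r(\pi')$, where $\pi'$ has weight zero, is unramified outside $S$, and has bounded conductor. By Harish-Chandra's finiteness theorem, $\pi'$ belongs to a finite set depending only on $S$.

**Step 4: the prime 2.** The prime 2 of $F$ has norm 4, and $\pi'$ is unramified there. Its Frobenius eigenvalues $\beta_1,\beta_2,\beta_3$ are algebraic numbers of absolute value 4. So
$$\delta(\pi')=\prod_{i\ne j}(\beta_i-4\beta_j)\ne0 .$$
Since $2\mid a$, the representation $V$ is an unramified twist of Steinberg at 2. Its Frobenius eigenvalues are in the ratio $1:4:16$. Thus $\delta(\pi')$ vanishes modulo a prime above $p$. As there are finitely many $\pi'$, this bounds $p$. ∎

*Proof of Theorem A.* Let $S$ be the set of primes dividing $3ABC$, and take a non-zero solution with $\gcd(x,y,z)=1$. If $n$ has a prime factor $p>p_0(S)$, then dividing the three terms by their greatest common divisor gives a $p$-triple. This is impossible.

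Otherwise $n$ has a divisor $m$ with $4\le m\le3p_0(S)$. By Faltings's theorem, each curve $AX^m+BY^m+CZ^m=0$ has finitely many rational points. For large $n$ this forces $|x|=|y|=|z|=1$, which is impossible because $A,B,C$ are odd. ∎

## 8. Proof of Theorem B

Let $K=\mathbb Q(\sqrt3)$ and $F=\mathbb Q(\zeta_{12})$. The extension $F/K$ is unramified at all finite places. The primes $\mathfrak q_2$ and $\mathfrak q_3$ of $K$ above 2 and 3 are inert in $F$, where their residue fields are $\mathbb F_4$ and $\mathbb F_9$.

**Lemma 8.1.** There is no $\pi$ over $F$ with all of the following properties:

- it is unramified outside 6;
- at $\mathfrak q_3$ it is an unramified twist of Steinberg;
- at $\mathfrak q_2$ it is a twist of Steinberg by a character whose cube is unramified.

*Proof.* Let $G$ be the unitary group of the standard hermitian form on $F^3$. By (A3), $\pi$ descends to $G$. The descent is Steinberg at $\mathfrak q_3$ and is $\mathrm{St}\otimes(\theta\circ\det)$ at $\mathfrak q_2$, where $\theta^3=1$.

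The self-dual $\mathcal O_F$-lattices form one genus. With $\eta=\eta_{F/K}$, its mass is [GHY]
$$2\cdot2^{-6}L(0,\eta)\,\zeta_K(-1)\,L(-2,\eta)=\frac1{32}\cdot\frac16\cdot\frac16\cdot\frac19=\frac1{12^3\cdot6}.$$
The standard lattice has automorphism group $\mu_{12}\wr S_3$, of order $12^3\cdot 6$. So it is the only class.

The double cosets of Iwahori level at $\mathfrak q_2\mathfrak q_3$ are therefore the orbits of $\mu_{12}\wr S_3$ on pairs $(l_2,l_3)$ of isotropic lines in $\mathbb F_4^3$ and $\mathbb F_9^3$. The line $l_2$ has exactly one zero coordinate, and $l_3$ has at most one. The group $\mu_3^3$ fixes $l_3$ and is transitive on the $l_2$ with given support. The group $\mu_4^3$ does the same with the roles reversed. So there are three orbits:

- (I) the zero coordinates of $l_2$ and $l_3$ coincide;
- (II) they differ;
- (III) $l_3$ has no zero coordinate.

Let $f\neq0$ be the Iwahori eigenvector in the descent of $\pi$. Every pair is fixed by a diagonal matrix of determinant $\omega$. So $\theta(\omega)=1$. The norm-one group at $\mathfrak q_2$ is $\mu_3$ times a pro-2 group, so $\theta=1$. Thus $f$ is a function on the three orbits. Being Steinberg at $\mathfrak q_2$, it sums to zero over the edges at each vertex of the Bruhat–Tits tree at $\mathfrak q_2$.

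Summing over the nine lines $l_2$ gives
$$f(\mathrm{III})=0,\qquad f(\mathrm I)+2f(\mathrm{II})=0 .$$

The other vertex of an edge is the sublattice $L_0$ of vectors that reduce into $l_2^\perp$. Its three edges correspond to the three self-dual lattices containing $L_0$. The norm-one vectors of the standard lattice are the $\zeta e_j$. So a pair has type I exactly when $L_0$ contains a norm-one vector orthogonal to $l_3$. This condition depends only on $L_0$ and $l_3$. Hence $3f(\mathrm I)=0$, and $f=0$, a contradiction. ∎

*Proof of Theorem B.* The case $4\mid n$ follows from [Bru]. The case where $n$ has an odd prime factor at most $10^7$ is known [Che, Dah, BCDY]. So suppose that there is a solution with $n=p>10^7$ prime.

**Step 1: descent.** We use the following facts from [Che, Dah], recalled in [MJ, §2]. Factoring in $\mathbb Z[i]$ gives
$$y^p=9w(u^2-3w^2),$$
with $\gcd(u,3w)=1$, $u$ even and $w$ odd. The curve $Y^2=X^3+2uX^2+3w^2X$ has multiplicative reduction at the primes $q\geq5$ dividing $y$. Its mod $p$ representation arises from an elliptic curve of conductor 96.

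Every curve of conductor 96 has a rational point of order 2. So, as in Step 1 of §7, $y$ is prime to $11$, $13$ and $p$.

Put
$$a=2\sqrt3\,w,\qquad b=u-\sqrt3\,w,\qquad c=u+\sqrt3\,w,\qquad t=a/c .$$
The elements $a,b,c$ are pairwise coprime, and $p\mid v(abc)$ for all $v\nmid6$. Moreover $v_{\mathfrak q_2}(a)=2$ and $3^{p-2}\mid w$.

**Step 2: automorphy.** Condition 1 of Theorem 5.1 is clear.

For condition 2, note that $2(2\pm\sqrt3)=(1\pm\sqrt3)^2$. So $t(3\pm2\sqrt3)$ equals $\pm(uw+w^2\sqrt3)$ up to squares. This is not a square in $\mathbb Z[\sqrt3]$, because $w^2$ is odd.

For condition 3, suppose that $P_t\in3E_t(K)$. The prime 11 splits in $K$. At both primes above it, $E_t$ has good reduction with 12 points, so $4P_t$ reduces to $O$. Since $x(2P_t)=(1+t)^2/4$, this means that
$$(t+1)(t^2-6t+1)\equiv0 .$$
The quadratic factor is irreducible modulo 11. So $t\equiv-1$ at both primes, and 11 divides $a+c=u+3\sqrt3\,w$. This contradicts $\gcd(u,w)=1$.

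Hence $V$ is automorphic.

**Step 3: the primes above 2 and 3.** At $\mathfrak q_2$, $V$ is an unramified twist of Steinberg. At $\mathfrak q_3$ we have $|t|<|3|^{9/2}$. So by Lemma 3.1 and (A1), $\mathcal V_t$ is Steinberg there, with unipotent inertia. (The obstructing identity $46^2+3^4=13^3$ has $w=1$ and fails this inequality.)

**Step 4: irreducibility.** Apply Lemma 6.1 with $r=2$, $M=3$ and $\mathfrak q$ of norm 13. For $m\le8$, both factors of
$$2^{3m}-1=(2^m-1)(4^m+2^m+1)$$
are less than $10^5$. The norm of $\Phi_{\mathfrak q}(\zeta)\in\mathbb Z[\omega]$ is at most $14^6<10^7$. So neither alternative of the lemma holds, and $\bar V|_{G_{F(\zeta_p)}}$ is absolutely irreducible.

**Step 5: conclusion.** By (H4), (2) and (A4), there is a $\pi'$ that is unramified outside 6 and has the same inertial types as $V$ at $\mathfrak q_2$ and $\mathfrak q_3$, including monodromy.

Now $c\equiv u\pmod{3^{p-2}}$, and 2 generates $\mathbb Z_3^\times$ modulo cubes. So $2^jc$ is a cube in $K_{\mathfrak q_3}$ for some $j$. Then $\pi'\otimes\kappa_2^{\,j}$ contradicts Lemma 8.1. ∎
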